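\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\dist{dist}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\ZZ{\mathbb Z}
\newcommand\bP{\mathbb P}
\newcommand\bE{\mathbb E}
\newcommand\cT{\mathcal T}
\newcommand\cJ{\mathcal J}
\newcommand\SL{\mathrm{SL}_2(\RR)}
\newcommand\ep\varepsilon
\newcommand\de\delta
\newcommand\la\lambda
\newcommand\ga\gamma
\newcommand\si\sigma
\newcommand\al\alpha
\newcommand\Lone{\xrightarrow[\mathrm{a.s.}]{L^1}}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
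\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Beltrami fields have positive metric entropy]{Beltrami fields have positive metric entropy\\ almost surely}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, almost surely, the bounded trajectories of a Gaussian random Beltrami field that have a positive Lyapunov exponent fill a positive fraction of $\RR^3$. They form stochastic seas enclosed by invariant tori of every knot type. This is the measure-theoretic form of Arnold's conjecture on the complexity of typical Beltrami fields. Chaos had previously been obtained only on sets not known to have positive volume, and the existence of even one Euclidean Beltrami field with positive metric entropy was an open problem. The main step is the construction of an open set of area-preserving maps of a disk with positive metric entropy, which builds on the strategy of the recent solution of Sinai's conjecture for the standard map. On the 3-torus, we show that the metric entropy of a random Beltrami field is comparable to its frequency, outside an event that is exponentially small in the multiplicity.
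\end{abstract}

\maketitle

\section{Introduction}

A Beltrami field on $\RR^3$ is a solution of
\[
\curl u=u\,.
\]
These fields are steady Euler flows, and they are the ones to which Arnold's structure theorem does not apply. Arnold~\cite{Ar65,Ar66} expected their stream lines to be as complicated as the orbits of celestial mechanics. In the usual picture of such a system, invariant tori and chaotic regions coexist and both occupy a positive volume.

Enciso and Peralta-Salas~\cite{Annals,Acta} constructed Beltrami fields with periodic orbits and invariant tori of any knot type. Enciso, Peralta-Salas and Romaniega~\cite{EPR} then introduced Gaussian random Beltrami fields and proved that, almost surely, these objects and horseshoes all appear with positive lower density. Later, Berger, Florio and Peralta-Salas~\cite{BFP} found Beltrami fields with homoclinic tangencies and universal dynamics, and with increasing unions of horseshoes of Hausdorff dimension~3.

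A horseshoe has zero volume, so these results do not say whether a randomly chosen fluid particle can move chaotically. In fact, it is posed as an open problem in~\cite[Section 2]{BFP} to show that some Euclidean Beltrami field has \emph{positive metric entropy}, that is, a bounded invariant set of positive volume on which the Lyapunov exponent is positive. Our goal is to prove that almost every Beltrami field has this property.

\subsection{Overview of positive metric entropy in low dimension}

The difficulty is already present for area-preserving maps of the disk. There are smooth examples with positive metric entropy~\cite{Katok79}, and Berger and Turaev~\cite{BT} showed that they accumulate at the identity. These constructions are delicate and are not known to survive perturbation. In the $C^1$ topology they do not, since a generic area-preserving surface map is either Anosov or has zero exponents almost everywhere~\cite{Bochi}. A Beltrami field, on the other hand, can only be made to \emph{approximate} a prescribed dynamics, so one needs an open set of examples.

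In September 2026, a preprint of OpenAI~\cite{OpenAI} established that the standard map of $\TT^2$ has positive metric entropy for all large values of the parameter. Slijep\v{c}evi\'c~\cite{Sl} made this effective and found the asymptotic size of the entropy. Both theorems concern one explicit family of maps of the torus. We are not aware of an earlier open set of area-preserving maps of the disk with positive metric entropy. We construct one in Theorem~\ref{T.map}.

\subsection{Gaussian random Beltrami fields on $\RR^3$}

Following~\cite{EPR}, the Gaussian random Beltrami field is
\[
u(x):=\sum_{l=0}^\infty\sum_{m=-l}^l a_{lm}\int_{|\xi|=1} i^l\,Y_{lm}(\xi)\,p(\xi)\,e^{i\xi\cdot x}\,dS(\xi)\,.
\]
Here $a_{lm}$ are independent standard Gaussians, $Y_{lm}$ are real orthonormal spherical harmonics, and
\[
p(\xi):=\tfrac18\big(\tfrac{15}\pi\big)^{1/2}(1+\sqrt7\,i\xi_1)\,(\xi_1^2-1,\ \xi_1\xi_2-i\xi_3,\ \xi_1\xi_3+i\xi_2)\,.
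\]
Let $\phi_t$ be the flow of $u$ and let $\chi_u(x):=\limsup_{t\to\infty}t^{-1}\log\|D\phi_t(x)\|$ be the Lyapunov exponent. If $\Lambda_R$ is the set of points whose whole orbit lies in the ball $B_R$, we set
\[
V^{\rm c}_u(R):=\big|\{x\in\Lambda_R:\chi_u(x)>0\}\big|\,,\qquad H_u(R):=\int_{\Lambda_R}\chi_u\,dx\,.
\]
By Pesin's formula~\cite{Pesin,Mane}, $H_u(R)$ is $|\Lambda_R|$ times the entropy of $\phi_1$ for the normalized volume on $\Lambda_R$. As in~\cite{EPR}, an invariant torus is called ergodic if the orbits on it are dense, and $V^{\rm t}_u(R;[\cT])$ is the volume of the union of the ergodic invariant tori in $B_R$ that are isotopic to $\cT$.

The following notion describes the coexistence of order and chaos. Given a closed curve $\ga$ and $\theta\in(0,1)$, a \emph{$\theta$-chaotic tube of type $[\ga]$} is an invariant closed solid torus $\mathcal N$, isotopic to a tubular neighborhood of $\ga$, that contains:
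\begin{enumerate}
\item a set of positive volume of ergodic invariant tori isotopic to $\partial\mathcal N$, and
\item a \emph{stochastic sea}: an invariant set of volume greater than $(1-\theta)|\mathcal N|$ on which the flow is ergodic for the volume and has a positive Lyapunov exponent.
\end{enumerate}
We denote by $N^{\rm c}_u(R;[\ga],\theta)$ the largest number of pairwise disjoint such tubes in $B_R$. The symbol $\Lone$ stands for convergence almost surely and in mean.

\begin{theorem}\label{T.R3}
Let $u$ be the Gaussian random Beltrami field. As $R\to\infty$:
\begin{enumerate}
\item There are constants $\nu^{\rm c},\nu^{\rm e}\in(0,\infty)$ such that
\[
\frac{V^{\rm c}_u(R)}{|B_R|}\Lone\nu^{\rm c}\,,\qquad \frac{H_u(R)}{|B_R|}\Lone\nu^{\rm e}\,.
\]
\item For any embedded torus $\cT$ there is a constant $\nu^{\rm t}([\cT])$, which is positive if $\cT$ bounds a solid torus, such that
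\[
\frac{V^{\rm t}_u(R;[\cT])}{|B_R|}\Lone\nu^{\rm t}([\cT])\,.
\]
\item For any closed curve $\ga$ and any $\theta\in(0,1)$ there is a constant $\nu([\ga],\theta)>0$ such that, almost surely,
\[
\liminf_{R\to\infty}\frac{N^{\rm c}_u(R;[\ga],\theta)}{|B_R|}\geq\nu([\ga],\theta)\,.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C.R3}
Almost surely, $u$ has infinitely many $\theta$-chaotic tubes of each knot type, for every $\theta$. Moreover, the Beltrami fields with positive metric entropy contain an open and dense set in the topology of locally uniform convergence, and some of them decay like $1/|x|$.
\end{corollary}

\begin{remark}
Every stochastic sea is accompanied by horseshoes~\cite{Katok80}, so (i) and (iii) strengthen the chaotic part of~\cite[Theorem 1.2]{EPR}. In (ii), the new point is that the limit exists; lower bounds were proved in~\cite{EPR}. We prove nothing about unbounded trajectories, and we do not compute the constants.
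\end{remark}

\subsection{Random Beltrami fields on the torus}

Let $\TT^3:=(\RR/2\pi\ZZ)^3$, $\mathcal Z_L:=\{k\in\ZZ^3:|k|^2=L\}$ and $d_L:=\#\mathcal Z_L$. The Gaussian ensemble of~\cite{EPR} with eigenvalue $L^{1/2}$ is
\[
u^L(x):=\Big(\frac{2\pi}{d_L}\Big)^{1/2}\sum_{k\in\mathcal Z_L}a_k\,p(k/L^{1/2})\,e^{ik\cdot x}\,.
\]
The real and imaginary parts of the $a_k$ are standard Gaussians, independent up to the relation $a_{-k}=\overline{a_k}$. Let $h(u^L)$ be the entropy of the time-one flow for the normalized volume. It is shown in~\cite[Theorem 1.6]{EPR} that the \emph{topological} entropy is at least of order $L^{1/2}$ with probability tending to~1, and that the \emph{expected} volume of invariant tori is bounded below. We prove the following.

\begin{theorem}\label{T.torus}
Let $\ga$ be a closed curve contained in a ball and let $\theta\in(0,1)$. There are $c,C>0$ such that, whenever $d_L\geq C$, the following holds with probability at least $1-e^{-c\,d_L}$:
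\begin{enumerate}
\item $u^L$ has at least $cL^{3/2}$ disjoint $\theta$-chaotic tubes of type $[\ga]$. Their stochastic seas fill a volume at least $c$, and so do their invariant tori.
\item $cL^{1/2}\leq h(u^L)\leq CL^{1/2}$.
\end{enumerate}
\end{theorem}

The exponent $d_L$ is optimal; see Remark~\ref{R.sharp}.

\subsection{Some technical remarks}

The architecture of our dynamical argument is due to~\cite{OpenAI}. From that paper come the idea of measuring the shortfall from maximal growth, the exponential bound for cancellations (proved through matched scales, a polynomial relation and nested covers), and the product estimate across a stretch of fast growth. Closing the argument at a fixed parameter by a bootstrap with a quadratic error is due to~\cite{Sl}. We use no result of these two preprints, and prove all that is needed.

There are three new ingredients. The first is a model map, a smoothed baker's map whose branches are sheared by different amounts. Its unstable direction is essentially constant, while its stable direction is a staircase approximation of a cubic. This asymmetry replaces the analysis of trigonometric identities in~\cite{OpenAI} by an elementary obstruction, which is stable under $C^4$ perturbations and requires only polynomial bounds where the map is not hyperbolic. The second is a short multiscale argument, which controls the boundaries of the slow stretches of an orbit by the erosion of their interiors. The third is the approximation of an arbitrary area-preserving map by the Poincar\'e map of a Beltrami field, inside a thin tube of any knot type and with an almost constant flux density. This is related to the universality theorem of~\cite{BFP}, but the proof is direct and does not use homoclinic tangencies.

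\subsection{Outline of the paper}

Section~\ref{S.model} introduces the model and its finite-time invariant curves. Section~\ref{S.two} proves the cancellation and product estimates, which are combined in Section~\ref{S.multi} to obtain a robust stochastic sea. Section~\ref{S.Beltrami} embeds this dynamics in a Beltrami field. Theorems~\ref{T.R3} and~\ref{T.torus} are proved in Sections~\ref{S.R3} and~\ref{S.torus}.

\section{Preliminaries about a sheared baker's map}\label{S.model}

\subsection{The model}

Let $Q:=[0,1]^2$, $Q_\de:=[\de,1-\de]^2$ and $0<\de<10^{-3}$. We fix the following smooth area-preserving diffeomorphisms of $\RR^2$, which depend only on $\de$.
\begin{itemize}
\item A map $\mathcal R$, supported in the interior of $Q$, that equals $(x,y)\mapsto(1-y,x)$ on $Q_\de$. Such maps are a standard tool in the Anosov--Katok method; see~\cite[Section 5]{FS}.
\item The flow $h_a$ of a Hamiltonian supported in the interior of $Q$ and equal to $y^2/2$ on $Q_\de$. Thus $h_a(x,y)=(x+ay,y)$ on $Q_{2\de}$ for $0\leq a\leq\de$.
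\item A map $\mathcal W$ supported in an annulus that lies in $(-\de,1+\de)^2\setminus Q$ and surrounds $Q$. In area-preserving coordinates on this annulus it is $(I,\varphi)\mapsto(I,\varphi+\omega(I))$, with $\omega$ nonconstant.
\end{itemize}
For a large integer $M$ and $0\leq k<M$, put
\[
a_k:=\de\,(k/M)^3\,,\qquad \kappa_k(x,y):=(Mx-k,y)\,,\qquad\kappa_k^*(x,y):=(x,My-M+1+k)\,.
\]
Let $g$ be equal to $\kappa_k^{-1}\circ\mathcal R\circ h_{a_k}\circ\kappa_k$ on each strip $\kappa_k^{-1}(Q)$, and to the identity outside $Q$. Our model is
\[
f_0:=\mathcal W\circ\mathcal R^{-1}\circ g\,.
\]

\begin{theorem}\label{T.map}
For each $\theta>0$ one can choose $\de$, $M$ and $\eta>0$ with the following property. Let $f:[-1,2]^2\to\RR^2$ be an area-preserving embedding with $\|f-f_0\|_{C^4}\leq\eta$. Let $\Omega$ be a compact set with $f(\Omega)=\Omega$ and $Q\subset\Omega\subset[-\de,1+\de]^2$. Then $\Omega$ contains an invariant set of area greater than $(1-\theta)|\Omega|$ on which $f$ is ergodic and has Lyapunov exponent at least $\frac12\log M$.
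\end{theorem}

The twist $\mathcal W$ ensures that such a set $\Omega$ exists. Indeed, by the KAM theorem~\cite{Moser,Poschel}, there is an integer $r\geq4$ for which the following holds.
\begin{quote}
(KAM) Every smooth area-preserving embedding $f$ that is $C^r$-close enough to $f_0$ has an invariant smooth closed disk $\Omega$ as above. It contains smooth invariant curves surrounding $Q$, with Diophantine rotation numbers, whose union has area bounded below independently of $f$.
\end{quote}

The proof of Theorem~\ref{T.map} occupies Sections~\ref{S.model}--\ref{S.multi}. There, $M$ is always large in terms of $\de$, and $\eta$ is small in terms of $\de$ and $M$. The constants denoted by $C$ or implicit in $O(\cdot)$ are absolute.

We only use the indices $k$ with $10\de\leq k/M\leq1-11\de$. A direct computation shows that on $\kappa_k^{-1}(Q_{2\de})$ the map $f_0$ is affine, with
\begin{equation}\label{affine}
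\kappa_k^*\circ f_0\circ\kappa_k^{-1}(X,y)=(X+a_ky,\,y)\,,\qquad Df_0=\begin{pmatrix}M&a_k\\0&1/M\end{pmatrix}.
\end{equation}
In particular, $f_0$ is affine on $V_k:=\kappa_k^{-1}(Q_{3\de})$ and $f_0^{-1}$ is affine on $V_k^*:=(\kappa_k^*)^{-1}(Q_{3\de})$.

The $j$th derivatives of $f_0^{\pm1}$ are bounded by $M^j$ times a constant depending on $\de$ and $j$. We can therefore set $\la:=C_\de M\geq M/\de$, and take $\eta$ small, so that on $[-\frac12,\frac32]^2$
\begin{equation}\label{bounds}
\|Df^{\pm1}\|\leq\la\,,\qquad\|D^jf^{\pm1}\|\leq\la^4\quad(2\leq j\leq4)\,,\qquad\|f^{\pm1}-f_0^{\pm1}\|_{C^4}\leq\la^{-30}\,.
\end{equation}
Note that $\log_\la M\to1$ as $M\to\infty$. The \emph{good set} is $G:=\bigcup_k\kappa_k^{-1}(Q_{10\de})\subset Q_{10\de}$. If $z\in G\cap V_k$, both $f(z)$ and $\kappa_k^*(f(z))$ lie in $Q_{8\de}$. Finally, let
\[
\psi(z):=\min\Big\{1,\ \tfrac M\de\dist\Big(z,\bigcup_k\kappa_k^{-1}(Q_{11\de})\Big)\Big\}\,.
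\]
This function is $\la$-Lipschitz, equals $1$ outside $G$, and vanishes outside a subset of $\Omega$ of area $O(\de)$.

\subsection{Shortfall and regular times}

In Sections~\ref{S.model}--\ref{S.multi}, $\bP$ and $\bE$ refer to the normalized area on $\Omega$, which is $f$-invariant, and $z_i:=f^i(z)$. For an interval $I=[a,b]$ with integer endpoints and length $|I|=b-a$, the \emph{shortfall} is
\[
s(I):=|I|-\log_\la\|Df^{b-a}(z_a)\|+\sum_{a\leq i<b}\psi(z_i)\,.
\]
It is nonnegative and superadditive. Adding one step to $I$ increases it by at most~3.

For $B\in\SL$, let $v(B)$ be a most contracted unit vector. Then $\|B^{-1}\|=\|B\|$, $|Bv(B)|=\|B\|^{-1}$, and every unit vector $v$ satisfies
\begin{equation}\label{svd}
\|B\|\,|v\wedge v(B)|\leq|Bv|\leq\|B\|^{-1}+\|B\|\,|v\wedge v(B)|\,.
\end{equation}
Here $\wedge$ is the determinant, and $|v\wedge v'|$ obeys the triangle inequality on unit vectors. Let $a<t<b$, $B_-:=Df^{a-t}(z_t)$ and $B_+:=Df^{b-t}(z_t)$. Testing $B_+B_-^{-1}$ on $B_-v(B_-)$ gives the last of the three bounds
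\begin{equation}\label{junction}
s([a,b])-s([a,t])-s([t,b])\leq\min\big\{2(t-a),\ 2(b-t),\ -\log_\la|v(B_-)\wedge v(B_+)|\big\}\,.
\end{equation}
The other two follow from submultiplicativity.

Fix $\ep:=10^{-4}$ and $\si_0:=10^{-7}$. A time $t$ is \emph{left regular up to $m$} if $s([t-j,t])\leq\ep j$ for $1\leq j\leq m$. In that case $\|Df^{-j}(z_t)\|\geq\la^{(1-\ep)j}$ for these $j$, and $z_{t-j}\in G$ if also $j<1/\ep$. \emph{Right regular} is defined with $[t,t+j]$, and \emph{regular} means both. We say that $t\in I$ is \emph{regular in $I$} if $s(J)\leq\ep|J|$ for every $J\subset I$ having $t$ as an endpoint.

The left endpoints of the intervals $J\subset I$ with $s(J)>\ep|J|$ can be covered greedily, from left to right, by nonoverlapping intervals of this kind. The same is true of the right endpoints. Superadditivity then gives the Pliss-type bound
\begin{equation}\label{pliss}
\#\{t\in I:\ t\text{ is not regular in }I\}\leq2s(I)/\ep\,.
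\end{equation}

\begin{lemma}\label{L.dir}
Fix a sign and put $B_l:=Df^{\pm l}(z)$. Let $v$ be a unit vector with $|B_mv|\leq4/\|B_m\|$.
\begin{enumerate}
\item If $\|B_l\|\geq\la^{(1-\ep)l}$ for $1\leq l_0\leq l\leq m$, then, for these $l$,
\[
|v\wedge v(B_l)|\leq\la^{-(2-4\ep)l}\,,\qquad|B_lv|\leq\la^{-(1-5\ep)l}\,.
\]
\item Let the sign be $+$ and let $0$ be right regular up to $m\geq1$. Then $v$ is vertical up to $O(1/M)$. If $m\geq2$ and $z\in V_k$, it is parallel to $(-a_k/M+O(M^{-3}),1)$.
\item Let the sign be $-$ and let $0$ be left regular up to $m\geq1$. Then $v$ is horizontal up to $O(1/M)$, and up to $O(\la^{-10})$ if $m\geq6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B_{l+1}$ preserves $\wedge$, we have $|v(B_l)\wedge v(B_{l+1})|\leq\la\|B_l\|^{-1}\|B_{l+1}\|^{-1}$. Likewise $|v\wedge v(B_m)|\leq4\|B_m\|^{-2}$. Summing gives the first bound in (i), and \eqref{svd} gives the second.

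In (ii) and (iii), the first $l\leq\min\{m,6\}$ steps are almost given by~\eqref{affine}, so $\|B_l\|\geq M^l/2$. In case (ii), $|B_l(-a_k/M,1)|\leq2/M$ for $l\leq2$. In case (iii), $|B_l(1,0)|\leq2M^{-l}$. Now apply \eqref{svd} and (i), with $l=1$, $2$ or $6$.
\end{proof}

In particular, if $t$ is regular in $[a,b]$, the left side of~\eqref{junction} is at most $\log_\la2$. This has two consequences. First, adding one step at a time,
\begin{equation}\label{mean}
\frac{\bE\,s([0,m])}m\leq\bE\,s([0,1])+\log_\la2+2\,\bP(0\text{ is not regular up to }m)\,.
\end{equation}
Second, fast growth can be concatenated almost without loss.

\begin{lemma}\label{L.concat}
Let $\al\leq\si_0$, $n\geq1/\si_0$ and $|I|\geq n$. Suppose that $s(J)\leq\al|J|$ for all $J\subset I$ with $n\leq|J|\leq3n$. Then $s(I)\leq(\al+1/n)|I|$. Moreover, if $[a-n,a+2n]\subset I$, at least $n/2$ times in $[a,a+n]$ are regular in $I$.
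\end{lemma}

\begin{proof}
We prove both claims by induction on $|I|$, the first one in the stronger form $s(I)\leq\al|I|+|I|/n-1$. Let $[a-n,a+2n]\subset I$. By~\eqref{pliss}, all but $6\al n/\ep\leq n/2$ times of $[a,a+n]$ are regular in $[a-n,a+2n]$. They are also regular in $I$, because proper subintervals $J$ with $|J|\geq n$ satisfy $s(J)\leq\ep|J|$ by induction. The bound for $s(I)$ holds by hypothesis if $|I|\leq3n$. Otherwise, split $I$ at one of these regular times. Both parts have length at least $n$, and the junction costs at most~1.
\end{proof}

\subsection{Leaves through a regular point}

\begin{lemma}\label{L.leaf}
Let $0$ be left regular up to $m\geq10$. Let $e$ be a unit vector such that $w:=|Df^m(z_{-m})e|\geq\frac14\|Df^m(z_{-m})\|$, and put
\[
\ga_j(t):=f^{m-j}(z_{-m}+te/w)\,,\qquad0\leq j\leq m\,.
\]
There is an interval $\mathcal I$, with $[-2\de,2\de]\subset\mathcal I\subset(-1,1)$, that the $x$-coordinate of $\ga_0$ maps diffeomorphically onto $[5\de,1-5\de]$. For $t\in\mathcal I$ the following holds.
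\begin{enumerate}
\item $\ga_0'(t)=\pm(1,0)+O(\la^{-10})$, and
\[
\la^{-j}\leq|\ga_j'(0)|\leq\la^{-(1-5\ep)j}\,,\qquad|\ga_j'(t)-\ga_j'(0)|\leq\la^{-20}|\ga_j'(0)|\,.
\]
In particular, $|\ga_j(t)-z_{-j}|<\la^{-0.99j}$ for $j\geq1$.
\item Let $e^\perp$ be the unit vector with $e\wedge e^\perp=1$, and let $N(t)$ be the vertical vector with $\ga_0'(t)\wedge N(t)=1$. There is a polynomial $P$ of degree at most $2$ such that, for all $\varsigma\in\RR$, the vector $Df^m(\ga_m(t))(e^\perp+\varsigma e)$ is parallel to
\[
N(t)+\big(w^2\varsigma+P(t)+O(\la^{-17})\big)\,\ga_0'(t)\,.
\]
\end{enumerate}
If $0$ is right regular, the same holds with time reversed and the two axes exchanged, except that now $\ga_0'(t)=\pm(0,1)+O(1/M)$.
\end{lemma}

We call $\ga_0(\mathcal I)$ a \emph{past leaf}, or a \emph{future leaf} in the reversed case. Since $z\in Q_{8\de}$, leaves lie in $Q$, and any past leaf meets any future leaf exactly once.

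\begin{proof}
The bounds at $t=0$ follow from~\eqref{bounds} and from Lemma~\ref{L.dir} with $v=\ga_0'(0)$. Let $k$ be the index with $z_{-1}\in V_k$. Consider an interval in $[-1,1]$, containing $0$, on which
\begin{equation}\label{boot}
|\ga_j'|\leq\la^{-0.99j}\quad(1\leq j\leq m)\,,\qquad\ga_1\in V_k\,.
\end{equation}
For $2\leq j<1/\ep$, the curve $\ga_j$ stays within $\la^{-1.98}$ of $z_{-j}\in G$, so it lies in a rectangle where $f_0$ is affine. By~\eqref{bounds}, for every $j\geq1$ the derivatives of $f$ of orders $2$ to $4$ along $\ga_j$ are thus bounded by $\la^{-20+0.01j}$.

Put $\beta_r:=0.98r+0.01$. We claim that
\begin{equation}\label{higher}
|\ga_j^{(r)}|\leq\la^{-20-\beta_rj}\qquad(2\leq r\leq4,\ 0\leq j\leq m)\,.
\end{equation}
Differentiate $\ga_{j-1}=f\circ\ga_j$ $r$ times. Apart from $Df\,\ga_j^{(r)}$, each term contains a higher derivative of $f$ and at least two factors $\ga_j^{(r_i)}$, with $\sum r_i=r$. By induction on $r$, starting from~\eqref{boot},
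\[
|\ga_{j-1}^{(r)}|\leq\la|\ga_j^{(r)}|+C\la^{-20-\beta_rj}\,.
\]
As $\ga_m^{(r)}=0$ and $\beta_r\geq1.97$, summing a geometric series proves~\eqref{higher}.

The case $r=2$ yields the estimates in (i), which improve the first condition in~\eqref{boot} strictly. By~\eqref{affine}, $\ga_1$ remains in the interior of $V_k$ while the $x$-coordinate of $\ga_0$ is in $[5\de,1-5\de]$. By continuity, \eqref{boot} holds on an interval $\mathcal I$ as in the statement. This proves (i).

For (ii), let $u_0$ be the vertical unit vector, and let $u_j$ be a unit normal to $\ga_j'(0)$ for $j\geq1$. Set $N_j(t):=u_j/(\ga_j'(t)\wedge u_j)$, so that $\ga_j'\wedge N_j=1$, $N_0=N$ and $N_m=we^\perp$. Area preservation gives
\[
Df(\ga_j)N_j=N_{j-1}+b_j\ga_{j-1}'\,,\qquad b_j=\frac{Df(\ga_j)u_j\wedge u_{j-1}}{(\ga_j'\wedge u_j)(\ga_{j-1}'\wedge u_{j-1})}\,.
\]
Hence $w(e^\perp+\varsigma e)=N_m+w^2\varsigma\ga_m'$ is mapped to $N_0+(w^2\varsigma+\sum_{j=1}^mb_j)\ga_0'$.

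The function $b_j$ is the product of the numerator and two reciprocals, which are bounded by $\la$, $2\la^j$ and $2\la^{j-1}$, respectively. By~\eqref{higher}, for $1\leq r\leq3$ the $r$th derivative of each factor is at most $C\la^{-17-0.97rj}$ times its bound. Therefore $|b_j'''|\leq C\la^{-17-0.91j}$. This is summable in $j$, so we can take as $P$ the second-order Taylor polynomial of $\sum_jb_j$.

The reversed statement is proved in the same way, with $f^{-1}$, $V_k^*$ and Lemma~\ref{L.dir}(ii).
\end{proof}

\section{Two estimates for orbits of almost maximal growth}\label{S.two}

\subsection{Folds are rare}

The orbit of $z$ has a \emph{fold of length $n$ at time $t$} if $s([t-n,t])\leq\si_0n$, $s([t,t+n])\leq\si_0n$, and some unit vector $v$ satisfies both $|Df^n(z_t)v|\leq1$ and $|Df^{-n}(z_t)v|\leq1$.

\begin{proposition}\label{P.fold}
For $n\geq10^4$, a fold of length $n$ at a given time has probability at most $2^{-n}$.
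\end{proposition}

\begin{proof}
We may take $t=0$. Choose $e\in\{(1,0),(0,1)\}$ with $|v\wedge e|\geq2^{-1/2}$, and put $v_j:=Df^j(z)v$ and $w_j:=|Df^j(z)e|$. Call $j$ \emph{usable} if $10\leq|j|\leq n/4$ and $j$ is regular in $[0,n]$ or in $[-n,0]$, according to its sign. By~\eqref{pliss}, there are at least $0.24n$ usable times of each sign.

\smallskip\noindent\emph{Step 1: Directions at usable times.}
Let $j>0$ be usable. We have $|v_j|\geq\la^{-j}$ and $|Df^{n-j}(z_j)v_j|\leq1$. By~\eqref{svd}, the angle between $v_j$ and $v(Df^{n-j}(z_j))$ is $O(\la^{-n/3})$. The same applies to $j<0$, so Lemma~\ref{L.dir} gives
\begin{equation}\label{dirs}
v_j\parallel(-a_k/M+O(M^{-3}),1)\ \text{ if }j>0,\ z_j\in V_k\,;\qquad v_j\parallel(1,O(\la^{-10}))\ \text{ if }j<0\,.
\end{equation}
In both cases, the same lemma shows that $v_j$ is almost orthogonal to $v(Df^{-j}(z_j))$. Hence $|v_j|\leq2/\|Df^j(z)\|$ by~\eqref{svd}. Since $w_j|v_j|\geq|e\wedge v|$, we get $w_j\geq\frac14\|Df^j(z)\|$.

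Thus Lemma~\ref{L.leaf} applies at time $j$, with $m=|j|$, to the line through $z$ in the direction $e$. Its first part shows that
\begin{equation}\label{sep}
w_{j^+}\geq\la^{0.99}w_j\qquad\text{for usable }j,j^+\text{ of the same sign with }|j|<|j^+|\,.
\end{equation}

\smallskip\noindent\emph{Step 2: Matching of scales.}
Consider the intervals of length $0.99$ centered at $\log_\la w_j-\frac32$ for usable $j>0$, and those centered at $\log_\la w_{j'}$ for usable $j'<0$. By~\eqref{sep}, each of the two families is disjoint and has total length at least $0.237n$. Both lie in $[-2,n/4+1]$, so they overlap in a set of length at least $n/5$. Therefore the set $\cJ$ of usable $j>0$ for which some usable $j'<0$ satisfies
\begin{equation}\label{match}
\la^{-5/2}\leq w_{j'}/w_j\leq\la^{-1/2}
\end{equation}
has at least $n/5$ elements.

Group the points with a fold according to $e$, the set of usable times, and $\cJ$. This gives at most $2^n$ Borel sets. Let $E$ be the intersection of one of them with a line $\mathcal L$ parallel to $e$.

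\smallskip\noindent\emph{Step 3: The constraint at one scale.}
For $z\in E$ and $j\in\cJ$, let $I_j(z):=\{z+te/w_j:t\in\mathcal I\}$ be the segment given by Lemma~\ref{L.leaf}. Its length is between $1/(2w_j)$ and $2/w_j$. It is a connected component of the set of points of $\mathcal L\cap\Omega$ whose $j$th iterate has $x$-coordinate in $[5\de,1-5\de]$. So, for fixed $j$, any two of these segments are disjoint or equal.

Fix $z$ and $j$, and take $j'$ as in~\eqref{match}. Let $z'=z+te/w_j$ be any point of $E\cap I_j(z)$. Write the vector of its fold as a multiple of $e^\perp+\varsigma e$, and let $f^j(z')\in V_k$. Both $j$ and $j'$ are usable for $z'$, so \eqref{dirs} holds for $z'$. On the leaf of $z$ at time $j'$, the point $z'$ has parameter $t':=tw_{j'}/w_j$, and $|t'|\leq2\de$. Applying Lemma~\ref{L.leaf}(ii) to $z$ at the times $j$ and $j'$, we obtain
\[
w_j^2\varsigma+P_1(t)=-a_k/M+O(M^{-3})\,,\qquad w_{j'}^2\varsigma+P_2(t')=O(\la^{-10})\,.
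\]
Here $P_1,P_2$ have degree at most 2 and do not depend on $z'$. Eliminating $\varsigma$ and using~\eqref{match}, we find that $a_k/M=P_3(t)+O(M^{-3})$ for another such polynomial.

Now $a_k=\de(k/M)^3$ and $k/M=x_0\pm t+O(1/M)$, where $x_0$ is the $x$-coordinate of $z_j$. Hence
\[
\big|(x_0\pm t)^3-\tfrac M\de P_3(t)\big|\leq C/M\,.
\]
The polynomial on the left is a cubic with leading coefficient $\pm1$. So $t$ lies in one of three fixed intervals of length $CM^{-1/3}$.

\smallskip\noindent\emph{Step 4: Nested covers.}
Let $U_j:=\bigcup_{z\in E}I_j(z)$, and let $j^+$ be the successor of $j$ in $\cJ$. For $z'\in E\cap I_j(z)$, \eqref{sep} and Lemma~\ref{L.leaf}(i) give $|I_{j^+}(z')|\leq C\la^{-0.99}|I_j(z)|$. By Step~3, the union of these segments $I_{j^+}(z')$ has length at most $M^{-1/4}|I_j(z)|$. Summing over the distinct segments $I_j(z)$ gives $|U_{j^+}|\leq M^{-1/4}|U_j|$.

Since $E\subset U_j\subset\Omega$ for all $j\in\cJ$, we conclude that $|E|\leq2M^{-(n/5-1)/4}$. Integrating over $\mathcal L$ and summing over the $2^n$ groups proves the proposition.
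\end{proof}

\subsection{Splicing a past with a future}

A \emph{past set of depth $m\geq10$} is a Borel set $A\subset\Omega$ on which $0$ is left regular up to $m$. A \emph{future set} is defined with right regularity. Given a past set $A$ of depth $m$ and a future set $B$ of depth $m'$, let $A*B$ be the set of $z''\in\Omega$ for which there are $z\in A$ and $z'\in B$ with
\[
|z''_{-j}-z_{-j}|<\la^{-0.99j}\quad(1\leq j\leq m)\,,\qquad|z''_j-z'_j|<\la^{-0.99j}\quad(1\leq j\leq m')\,.
\]
This set is relatively open in $\Omega$.

\begin{proposition}\label{P.splice}
For any past sets $A,A'$ and future sets $B,B'$, of arbitrary depths,
\[
\bP(A\cap B)\,\bP(A'\cap B')\leq C\,\bP(A*B')\,\bP(A'*B)\,.
\]
\end{proposition}

\begin{proof}
At each point of $A$, one of the two coordinate vectors can serve as $e$ in Lemma~\ref{L.leaf}. Split $A$ into two Borel parts accordingly, and consider one part. Its past leaves lie in level sets of $F:=e\wedge f^{-m}$. Along a leaf $|\nabla F|=w|\ga_0'|$, which is nonzero and constant up to a factor $1+O(\la^{-20})$. In particular, two leaves are disjoint or equal.

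Label each leaf by its height at $x=\frac12$. Using the nearby level curves of $F$, the label extends to a smooth function $\pi$ in a neighborhood of each leaf. On the leaf,
\[
\nabla\pi=\nabla F/\partial_yF(\tfrac12,\pi)=(0,1)+O(1/M)\,.
\]
The set of labels is analytic, hence measurable. Let $\langle A\rangle$ be the larger of the measures of the label sets of the two parts. Define $\pi'$ and $\langle B\rangle$ in the same way, with future leaves. Then $\nabla\pi'=(1,0)+O(1/M)$.

Take one part of $A$ and one part of $B$. The map $(\pi',\pi)$ is a bijection from the set of intersection points of their leaves onto the product of the label sets, with Jacobian $1+O(1/M)$. Every point of $A\cap B$ is such an intersection point, and every intersection point belongs to $A*B$ by Lemma~\ref{L.leaf}(i). Therefore
\[
\bP(A\cap B)\leq C\langle A\rangle\langle B\rangle\,,\qquad\langle A\rangle\langle B\rangle\leq C\,\bP(A*B)\,.
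\]
Apply the first bound to $(A,B)$ and $(A',B')$, and the second to $(A,B')$ and $(A',B)$.
\end{proof}

\section{An area-preserving map with a stable stochastic sea}\label{S.multi}

In this section we prove Theorem~\ref{T.map}. Fix the absolute constants $c_1:=\si_0^2/1000$ and $K:=\lceil400/c_1\rceil$. Let $n_0\geq40/\si_0$ be an integer to be chosen later, and put $n_\ell:=K^\ell n_0$.

\subsection{Slow blocks and edges}

At level $\ell$, with $n=n_\ell$, \emph{block $i$} is the set of times $\{in,\dots,(i+1)n-1\}$. We attach to it the quantity
\[
x_i:=\max\big\{s(J)/|J|:\ J\text{ starts in block }i,\ n\leq|J|\leq3n\big\}\,,
\]
which depends only on the orbit during $[in,(i+4)n]$. It is stable in the following sense.
\begin{quote}
(S) If two orbits are $\la^{-38n}$-close at some time in $[in,(i+4)n]$, their values of $x_i$ differ by at most $1/n$.
\end{quote}
Indeed, by~\eqref{bounds} they are $\la^{-34n}$-close on the whole interval. So the products of at most $3n$ matrices that define $s(J)$ differ by $O(\la^{-20n})$. These products have norm at least~1, and $\psi$ is $\la$-Lipschitz.

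Let $r_\ell:=\bP(\si-1/n_\ell<x_0\leq\si)$. Averaging over $\si$, we can fix $\si\in[\si_0/2,\si_0]$ such that
\begin{equation}\label{generic}
\sum_{\ell\geq0}r_\ell\leq C/n_0\,.
\end{equation}
A block is \emph{slow} if $x_i>\si$, and \emph{fast} otherwise. It is \emph{dirty} if $x_i>\si/10$, and \emph{clean} otherwise. A slow block followed by 80 fast blocks is a \emph{right edge}, and one preceded by 80 fast blocks is a \emph{left edge}. By stationarity, both events have the same probability, which we call $q_\ell$. Finally, put
\[
p_\ell:=\bE\,s([0,1])+\log_\la2+\bP(0\text{ is not regular up to }200n_\ell)\,.
\]
This is nondecreasing in $\ell$. Since $x_0\leq s([0,4n])/n$, \eqref{mean} gives
\begin{equation}\label{markov}
\bP(x_0>\si/20)\leq Cp_\ell\,.
\end{equation}

\begin{lemma}\label{L.bridge}
There is an absolute constant $p_*>0$ with the following property. Suppose that $p_\ell\leq p_*$ and $|i|>80$. Then the probability that block $0$ is slow, block $i$ is dirty, and all the blocks in between are fast is at most $C(p_\ell q_\ell+r_\ell)$.
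\end{lemma}

\begin{proof}
Take $i>80$. On this event, Lemma~\ref{L.concat} gives at least $n/2$ times $t\in[40n,41n]$ that are regular in $[n,in]$. By averaging over $t$, it suffices to bound $\bP(A\cap B)$ for each fixed $t$, where
\begin{align*}
A&:=\{x_0>\si,\ t\text{ is left regular up to }t-n\}\,,\\
B&:=\{x_i>\si/10,\ t\text{ is right regular up to }in-t\}\,.
\end{align*}
Both depths are at least $39n$. Let $Z$ be the event that $t$ is regular up to $200n$ and $x_{81},\dots,x_{160}\leq\si/2$. By~\eqref{markov}, $\bP(Z)\geq\frac12$ if $p_*$ is small. Proposition~\ref{P.splice}, with the origin of time at $t$ and $A'=B'=Z$, yields
\[
\bP(A\cap B)\leq C\,\bP(A*Z)\,\bP(Z*B)\,.
\]

By (S), $x_i>\si/20$ on $Z*B$, so $\bP(Z*B)\leq Cp_\ell$. Also by (S), on $A*Z$ we have $x_0>\si-1/n$, and the blocks $81,\dots,160$ are fast. So either $\si-1/n<x_0\leq\si$, or the last slow block among $0,\dots,80$ is a right edge. Thus $\bP(A*Z)\leq r_\ell+81q_\ell$.

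For $i<-80$, argue in the same way with the interval $[(i+1)n,0]$, times $t\in[-41n,-40n]$, the blocks $-160,\dots,-81$, and left edges.
\end{proof}

\subsection{Passing from one level to the next}

We refer to the blocks of level $\ell$ as \emph{children} and to those of level $\ell+1$ as \emph{parents}. Put $n:=n_\ell$ and $m:=\lceil\si Kn/20\rceil\geq n$. Let $X_\ell$ be the event that one of the following occurs among the children of index $|i|\leq100K$:
\begin{enumerate}
\item[(X1)] a slow child and a dirty child are separated by at least 80 children, all of them fast;
\item[(X2)] there is a fold of length $m$ at some time in these children;
\item[(X3)] some child has $\si-1/n<x_i\leq\si$.
\end{enumerate}
By Lemma~\ref{L.bridge} and Proposition~\ref{P.fold}, if $p_\ell\leq p_*$ then
\begin{equation}\label{PX}
\bP(X_\ell)\leq C\big(p_\ell q_\ell+r_\ell+n_\ell2^{-n_\ell}\big)\,.
\end{equation}

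\begin{lemma}\label{L.parent}
Outside $X_\ell$, the following holds.
\begin{enumerate}
\item There are no $80$ consecutive fast children between two slow children of index $|i|\leq100K$.
\item If parent $I$ is slow and $|I|\leq90$, there are slow children $i_1,i_2\in[IK,(I+4)K)$ with $i_2-i_1\geq c_1K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Slow blocks are dirty, so (i) follows from the absence of (X1).

For (ii), take $J=[a,b]$ starting in parent $I$, with $Kn\leq|J|\leq3Kn$ and $s(J)>\si|J|$. Consider the children that contain the times $a,\dots,b-1$. If all were fast, they would have $x_i\leq\si-1/n$, as (X3) does not occur. Lemma~\ref{L.concat} would then give $s(J)\leq\si|J|$. So some are slow. Let $i_1$ and $i_2$ be the first and last of these, and suppose that $i_2-i_1<c_1K$.

As (X1) does not occur, the children under consideration that lie outside $[i_1-80,i_2+80]$ are clean. Pick $t\in J$ in child $i_1$, and let $J'\subset J$ have $t$ as an endpoint. Apply Lemma~\ref{L.concat} to the clean part of $J'$ if it has length at least $n$, and charge 3 to every other step. This gives
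\begin{equation}\label{flank}
s(J')\leq\tfrac\si5|J'|+3(c_1K+162)n\leq\tfrac\si5|J'|+\tfrac\si2m\,.
\end{equation}
Hence $s([a,t])+s([t,b])\leq\si|J|/2$, and the left side of~\eqref{junction} is at least $\si Kn/2\geq9m$. It follows that $t-a$ and $b-t$ exceed $4m$, and that $|v(B_-)\wedge v(B_+)|\leq\la^{-9m}$.

By~\eqref{flank}, $s(J')\leq\si|J'|$ when $|J'|\geq m$. Lemma~\ref{L.dir}(i) with $l_0=m$ then shows that $|Df^{\pm m}(z_t)v(B_\pm)|\leq\la^{-m/2}$. Consequently $|Df^{\pm m}(z_t)v(B_+)|\leq1$ for both signs. This is a fold of length $m$, which is excluded.
\end{proof}

Call block $i$ \emph{deep} if no run of 80 consecutive fast blocks meets $\{i-5,\dots,i+5\}$. Let $D_\ell\subset\ZZ$ be the union of the deep blocks of level $\ell$. The random sets of times considered below are stationary under some shift. We denote by $\rho(\cdot)$ their density, that is, the expected proportion of a period that they occupy. The next lemma says that the deep set essentially decreases, and that each edge erodes a definite part of it.

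\begin{lemma}\label{L.erode}
For every $\ell\geq0$,
\[
\rho(D_{\ell+1}\setminus D_\ell)\leq\bP(X_\ell)\,,\qquad q_{\ell+1}\leq\frac8{c_1}\,\rho(D_\ell\setminus D_{\ell+1})+\bP(X_\ell)\,.
\]
\end{lemma}

\begin{proof}
We work outside $X_\ell$ and use Lemma~\ref{L.parent}. If parent $0$ is deep, there are slow parents in $[-84,-5]$ and in $[5,84]$. So there are slow children in $[-84K,-K)$ and in $[5K,88K)$, with no run of 80 fast children between them. Hence all the children of parent $0$ are deep. This gives the first bound.

If parent $0$ is a right edge, the parents $0,\dots,3$ are not deep. They contain slow children $i_1,i_2$ with $i_2-i_1\geq c_1K$. The children in $(i_1+85,i_2-85)$ are deep, and there are at least $c_1K/2$ of them. Taking expectations,
\[
\tfrac12c_1K\big(q_{\ell+1}-\bP(X_\ell)\big)\leq4K\rho(D_\ell\setminus D_{\ell+1})\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T.map}}

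Put $S_N:=p_0+\sum_{\ell<N}\bP(X_\ell)$. By~\eqref{markov}, both $q_0$ and $\rho(D_0)$ are at most $Cp_0$. The first bound of Lemma~\ref{L.erode} then gives
\[
\rho\Big(\bigcup_{\ell\leq N}D_\ell\Big)\leq CS_N\,,\qquad\sum_{\ell<N}\rho(D_\ell\setminus D_{\ell+1})\leq\rho(D_0)+\sum_{\ell<N}\rho(D_{\ell+1}\setminus D_\ell)\leq CS_N\,.
\]
The second bound of the lemma now shows that $\sum_{\ell\leq N}q_\ell\leq CS_N$.

Suppose that a time $t$ is regular up to $n_0$ but not up to $200n_{N+1}$. Then, for some $\ell\leq N$, it is an endpoint of an interval $J$ with $n_\ell\leq|J|\leq200Kn_\ell$ and $s(J)>\ep|J|$. By Lemma~\ref{L.concat}, $J$ meets a slow block of level $\ell$. If $t\notin D_\ell$, there is also a run of 80 fast blocks near $t$, and so there is an edge within $200K+100$ blocks of $t$. Taking densities,
\[
p_{N+1}\leq p_0+\rho\Big(\bigcup_{\ell\leq N}D_\ell\Big)+C\sum_{\ell\leq N}q_\ell\leq CS_N\,.
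\]

Let $Y_N:=p_{N+1}+\sum_{\ell\leq N}q_\ell$ and $Y_{-1}:=0$. Combining these bounds with~\eqref{generic} and~\eqref{PX}, we find an absolute constant $C_*$ such that
\[
Y_N\leq C_*\big(p_0+1/n_0+Y_{N-1}^2\big)\qquad\text{provided that }Y_{N-1}\leq p_*\,.
\]
If $p_0+1/n_0$ is small enough, induction gives $Y_N\leq2C_*(p_0+1/n_0)$ for all $N$.

We can make $p_0+1/n_0$ as small as we wish. Indeed, if $\psi$ vanishes along $j$ consecutive steps, the derivative over these steps has norm at least $(M/2)^j$, because it preserves the cone $|y|\leq|x|$. So $p_0\leq Cn_0\de+o(1)$ as $M\to\infty$. We choose $n_0$, $\de$, $M$ and $\eta$, in this order. We conclude that
\[
Z_\infty:=\{z\in\Omega:\ 0\text{ is regular up to every }m\}
\]
satisfies $\bP(Z_\infty)>1-\theta$. On this set the Lyapunov exponent is at least $(1-\ep)\log\la\geq\frac12\log M$.

It remains to prove ergodicity on $\bigcup_if^i(Z_\infty)$, which we do by a version of Hopf's argument. Let $\varphi$ be continuous and let $\varphi^*$ be its Birkhoff average, which is almost everywhere the same in both directions of time. Suppose that $Z_\infty\cap\{\varphi^*<\al\}$ and $Z_\infty\cap\{\varphi^*>\al'\}$ both have positive area, for some $\al<\al'$.

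Let $A_m\subset Z_\infty$ be the set where the average of $\varphi$ over $z_{-m},\dots,z_{-1}$ is less than $\al$. Let $B_m\subset Z_\infty$ be the set where the average over $z_1,\dots,z_m$ exceeds $\al'$. Their areas are bounded below for large $m$. Each is both a past set and a future set of depth $m$, so Proposition~\ref{P.splice} gives
\[
\bP(A_m)\,\bP(B_m)\leq C\,\bP(A_m*B_m)\,.
\]
By uniform continuity, for large $m$ the two averages differ by at least $(\al'-\al)/2$ on $A_m*B_m$. This is impossible, as their difference tends to $0$ in measure. So $\varphi^*$ is almost everywhere constant on $Z_\infty$, and hence on $\bigcup_if^i(Z_\infty)$. Since continuous functions are dense in $L^1$, the theorem follows.\qed

\section{A Beltrami field on $\RR^3$ with a stable stochastic sea}\label{S.Beltrami}

\begin{theorem}\label{T.Beltrami}
Let $\ga$ be a closed curve and $\theta\in(0,1)$. There are a Beltrami field $u_*$ on $\RR^3$, decaying like $1/|x|$, and constants $R_0,c_0>0$ with the following property. Every smooth divergence-free field that is close enough to $u_*$ in $C^{r+1}(B_{R_0})$ has a $\theta$-chaotic tube of type $[\ga]$ in $B_{R_0}$. The volume of its stochastic sea, the Lyapunov exponent there, and the volume of its invariant tori are all at least $c_0$.
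\end{theorem}

Here $r$ is the integer in (KAM). As in~\cite{Annals}, we construct a local field by the Cauchy--Kovalevskaya theorem. We then use the following global approximation theorem~\cite[Theorem 8.3]{Acta}.
\begin{quote}
(GA) A Beltrami field defined near a compact set with connected complement can be approximated on that set, in any $C^k$ norm, by Beltrami fields on $\RR^3$ that decay like $1/|x|$.
\end{quote}

\subsection{Local Beltrami fields near a knot}

After an isotopy, we can assume that $\ga$ is analytic. Parametrize it by arc length $\al\in\RR/|\ga|\ZZ$. Choose a positively oriented, periodic, analytic orthonormal frame $(T,N_1,N_2)$ with $T=\ga'$. We write nearby points as $\ga(\al)+xN_1(\al)+yN_2(\al)$, and put $\zeta:=x+iy$.

\begin{lemma}\label{L.local}
For each $k\geq1$ and each periodic analytic complex-valued function $a(\al)$, there is a Beltrami field $w_{k,a}$ near $\ga$ whose flow is given by
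\[
\dot\al=O(|\zeta|^k)\,,\qquad(\dot x,\dot y)=\nabla_{x,y}\Real\big(a(\al)\zeta^k\big)+O(|\zeta|^k)\,.
\]
There is also a Beltrami field $w_0$ near $\ga$ that equals $T$ on $\ga$.
\end{lemma}

\begin{proof}
Let $d\geq1$ and let $b(\al)$ be periodic and analytic. By the Cauchy--Kovalevskaya theorem, the equation $\Delta\Psi+\Psi=0$ has a solution $\Psi_{d,b}$ near $\ga$ with the same Cauchy data on $\{y=0\}$ as $\Real(b\zeta^d)$. We claim that
\[
\Psi_{d,b}=\Real(b\zeta^d)+O(|\zeta|^{d+1})\,.
\]
Indeed, $\Delta+1-\partial_x^2-\partial_y^2$ lowers the order of vanishing along $\ga$ by at most one. So the difference $F:=\Psi_{d,b}-\Real(b\zeta^d)$ satisfies $(\Delta+1)F=O(|\zeta|^{d-1})$. If the lowest homogeneous part of $F$ had degree at most $d$, it would be harmonic in $(x,y)$ with zero Cauchy data, and would therefore vanish.

If a vector field $A$ satisfies $\Delta A+A=0$, then
\[
\mathcal BA:=\curl A+\curl\curl A=\curl A+A+\nabla\Div A
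\]
is a Beltrami field. Choose a constant unit vector $e$ that is nowhere tangent to $\ga$, so that $\beta:=e\cdot N_1+ie\cdot N_2$ does not vanish. Take $A:=\Psi_{k+1,b}\,e$ with $b:=a/((k+1)\beta)$. Then $\Div A=\Real(a\zeta^k)+O(|\zeta|^{k+1})$, while $A$ and $\curl A$ are $O(|\zeta|^k)$. So $w_{k,a}:=\mathcal BA$ is as required.

Applying the claim with $d=1$ to each Cartesian component, we also obtain a solution $A=-yN_1+O(|\zeta|^2)$. On $\ga$ we have $A=0$, $\curl A=T$ and $\Div A=0$. Thus $\mathcal BA-T$ is normal to $\ga$ there, and we can cancel it by subtracting a field $w_{1,a}$.
\end{proof}

\subsection{Approximation by harmonic polynomials}

\begin{lemma}\label{L.harmonic}
Let $F$ be a smooth diffeomorphism of $\RR^2$ that preserves area and orientation. On any compact set, $F$ can be approximated in $C^r$ by finite compositions of time-one maps of the fields $\nabla\Real(a\zeta^k)$, with $a\in\mathbb C$ and $k\geq1$.
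\end{lemma}

\begin{proof}
Let $\mathcal G$ be the class of diffeomorphisms that admit such approximations on every compact set. It is closed under composition and under local $C^r$ limits. The fields in the statement are the Hamiltonian fields of the homogeneous harmonic polynomials. For $k=2$ they give all symmetric traceless matrices. These generate the Lie algebra of $\SL$, so $\SL\subset\mathcal G$.

Conjugating by $(x,y)\mapsto(\mu x,y/\mu)$ turns the Hamiltonian $c\mu^{-k}\Real\zeta^k$ into $c\Real(x+iy/\mu^2)^k$, which tends to $cx^k$ as $\mu\to\infty$. Conjugating by rotations, we see that $\mathcal G$ contains the flow of any multiple of a power of a linear form.

These shears suffice, as shown by Turaev~\cite{Turaev}; we recall why. The maps $(F(t\,\cdot)-F(0))/t$ join $DF(0)$ to $F-F(0)$. So, up to affine maps, $F$ is the time-one map of a smooth time-dependent Hamiltonian. On a compact set, approximate this Hamiltonian by one that is piecewise constant in time and polynomial in space. Every polynomial is a linear combination of powers of linear forms, so the Lie--Trotter formula concludes the proof.
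\end{proof}

\subsection{Proof of Theorem~\ref{T.Beltrami}}

Let $f_0$ be the map that Theorem~\ref{T.map} provides for $\theta/2$. Given finitely many periodic analytic functions $a_k(\al)$ and a small $\varrho>0$, consider the local Beltrami field
\[
w^\varrho:=w_0+\sum_k\varrho^{2-k}\,w_{k,a_k}\,.
\]
In the variable $Z:=\zeta/\varrho$, its flow is
\begin{equation}\label{rescaled}
\dot\al=1+O(\varrho)\,,\qquad\dot Z=B(\al)Z+\nabla\Real\sum_ka_k(\al)Z^k+O(\varrho)\,.
\end{equation}
The errors are uniform, with all derivatives, for $Z$ in compact sets. The real matrix $B(\al)$ is the normal linearization of $w_0$. It is traceless, because $\Div w_0=0$ and $\dot\al=1$ on $\ga$. Let $\Pi\in\SL$ be the monodromy of $\dot Z=B(\al)Z$.

We first choose the $a_k$ so that the period map of~\eqref{rescaled} with $\varrho=0$ is $C^r$-close to $f_0$ on $[-2,3]^2$. Approximate $\Pi^{-1}\circ f_0$ by a composition as in Lemma~\ref{L.harmonic}. Realize this composition by piecewise constant coefficients of size $O(1/h)$, supported in $0\leq\al\leq h$. As $h\to0$, the period map tends to this composition followed by $\Pi$. Then approximate the coefficients in $L^1$ by trigonometric polynomials, which changes the period map by an arbitrarily small amount in $C^r$.

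Next, fix $\varrho$ small. The Poincar\'e map of $w^\varrho$ on $\{\al=0\}$ is then $C^r$-close to $f_0$ on $[-2,3]^2$, and the return time is close to $|\ga|$. The orbit segments involved lie in the interior of a thin solid torus around $\ga$, whose complement is connected. Use (GA) to approximate $w^\varrho$ on this solid torus by a global field $u_*$, and let $B_{R_0}$ contain the solid torus.

Let $u$ be divergence-free and $C^{r+1}$-close to $u_*$. Its Poincar\'e map is still close to $f_0$. It preserves the flux form, which in the coordinates $Z=(Z_1,Z_2)$ is $\varrho^2\Theta\,dZ_1\wedge dZ_2$ with $\Theta$ $C^r$-close to $1$. The change of variables
\[
(Z_1,Z_2)\mapsto\Big(\int_0^{Z_1}\Theta(t,Z_2)\,dt,\ Z_2\Big)
\]
is close to the identity. It conjugates the Poincar\'e map to an area-preserving embedding $f$ of $[-1,2]^2$, as close to $f_0$ in $C^r$ as we wish.

Now (KAM) and Theorem~\ref{T.map} apply to $f$. The orbits through the disk $\Omega$ fill an invariant solid torus $\mathcal N$. It meets each normal disk of $\ga$ in a disk, so it is isotopic to a tubular neighborhood of $\ga$. The invariant curves yield ergodic invariant tori isotopic to $\partial\mathcal N$. The ergodic set of Theorem~\ref{T.map} yields an ergodic invariant set of the flow with a positive Lyapunov exponent. Since volume is the integral of the return time against the flux, and the return time is almost constant, this set fills more than a fraction $1-\theta$ of $\mathcal N$. All the lower bounds are uniform in $u$.\qed

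\section{Asymptotics on $\RR^3$}\label{S.R3}

From now on, $\bP$ and $\bE$ refer to the Gaussian fields. We give the space of Beltrami fields the topology of locally uniform convergence, which by elliptic regularity is also that of local $C^\infty$ convergence. Let $\tau_yu:=u(\cdot+y)$. We use two facts from~\cite[Propositions 3.7 and 3.8]{EPR}. First, every nonempty open set of Beltrami fields has positive probability. Second, the law of $u$ is translation invariant, and for every integrable $\Phi$
\begin{equation}\label{wiener}
\frac1{|B_R|}\int_{B_R}\Phi(\tau_yu)\,dy\Lone\bE\Phi\,.
\end{equation}

\subsection{Proof of Theorem~\ref{T.R3}}

Let $W(R)$ be one of $V^{\rm c}_u(R)$, $H_u(R)$ and $V^{\rm t}_u(R;[\cT])$. For $b>0$, define $\Phi_b(u)$ to be, respectively:
\begin{itemize}
\item the indicator of the event that $0\in\Lambda_b$ and $\chi_u(0)>0$;
\item $\chi_u(0)$ if $0\in\Lambda_b$, and zero otherwise;
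\item the indicator of the event that $0$ lies on an ergodic invariant torus in $B_b$ isotopic to $\cT$.
\end{itemize}
The first two functions are Borel. The third event is the projection of a Borel set of pairs formed by a field and a smooth embedding of $\TT^2$. Indeed, isotopy classes are open, tangency is a closed condition, and density of all the orbits is a $G_\delta$ condition. So this event is analytic, hence universally measurable. The same argument applies to the union of tori that defines $V^{\rm t}_u$.

The functions $\Phi_b$ increase with $b$ to a limit $\Phi$, and
\begin{equation}\label{sandwich}
\int_{B_{R-b}}\Phi_b(\tau_yu)\,dy\leq W(R)\leq\int_{B_R}\Phi(\tau_yu)\,dy\,.
\end{equation}
We must check that $\Phi$ is integrable in the case of the entropy. The exponent $\chi_u$ is at most the time average of $|\nabla u|$ along the orbit. Birkhoff's theorem on $\Lambda_R$ therefore gives
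\begin{equation}\label{ruelle}
H_u(R)\leq\int_{B_R}|\nabla u|\,dx\,.
\end{equation}
Taking expectations in~\eqref{sandwich} and letting $R\to\infty$ shows that $\bE\Phi_b\leq\bE|\nabla u(0)|<\infty$ for all $b$.

Apply~\eqref{wiener} to both sides of~\eqref{sandwich}, and then let $b\to\infty$. This proves that $W(R)/|B_R|\Lone\bE\Phi$.

Let $\mathcal O$ be the open set of Beltrami fields given by Theorem~\ref{T.Beltrami}. In case (ii) we take as $\ga$ a core of the solid torus bounded by $\cT$. Then $W(R_0)>0$ on $\mathcal O$ and $\bP(\mathcal O)>0$. By~\eqref{sandwich}, $|B_{R_0}|\,\bE\Phi\geq\bE W(R_0)>0$. This proves (i) and (ii).

For (iii), \eqref{wiener} shows that the set $\{y\in B_{R-R_0}:\tau_yu\in\mathcal O\}$ has volume $(\bP(\mathcal O)+o(1))|B_R|$ almost surely. A maximal $2R_0$-separated subset of it has at least $(\bP(\mathcal O)+o(1))|B_R|/|B_{2R_0}|$ points. The balls of radius $R_0$ around these points are disjoint, and each contains a $\theta$-chaotic tube of type $[\ga]$.\qed

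\begin{proof}[Proof of Corollary~\ref{C.R3}]
The first claim follows from (iii), since there are countably many knot types and it suffices to consider rational $\theta$. The set of fields with a translate in $\mathcal O$ is open and has probability~1. It is dense because every nonempty open set has positive probability. It contains $u_*$, which decays like $1/|x|$.
\end{proof}

\section{The Gaussian ensemble on the torus}\label{S.torus}

For $z\in\TT^3$, the rescaled field $u^{L,z}(x):=u^L(z+L^{-1/2}x)$ is a Beltrami field on $\RR^3$. Its law depends only on the set $L^{-1/2}\mathcal Z_L$. By~\cite[Lemma 7.2]{EPR}, this law converges weakly to that of $u$, in the $C^k$ topology on any ball, when $L\to\infty$ through integers not congruent to $0$, $4$ or $7$ modulo~$8$. Every sum of three squares is a power of $4$ times such an integer, and $\mathcal Z_{4L}=2\mathcal Z_L$. So the convergence holds whenever $d_L\to\infty$.

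\begin{proof}[Proof of Theorem~\ref{T.torus}]
We use Gaussian concentration, as Nazarov and Sodin~\cite{NS} did for nodal domains. Constants may now depend on $\ga$ and $\theta$. Take $u_*$ and $R_0$ from Theorem~\ref{T.Beltrami}. By elliptic estimates, there is $\eta_0>0$ such that the conclusion of that theorem holds for every Beltrami field $w$ for which
\[
\Phi(w):=\max\big\{0,\ 1-\eta_0^{-1}\|w-u_*\|_{L^2(B_{2R_0})}\big\}
\]
is positive. Choose $N\geq cL^{3/2}$ points $z_1,\dots,z_N\in\TT^3$ that are the centers of disjoint balls of radius $2R_0L^{-1/2}$, and set
\[
F:=\frac1N\sum_{j=1}^N\Phi(u^{L,z_j})\,.
\]
The function $\Phi$ is bounded and continuous. Hence $\bE F\to\bE\Phi(u)=:4\nu_*$ as $d_L\to\infty$, and $\nu_*>0$ because open sets have positive probability.

The field $u^L$ is a linear function of a standard Gaussian vector $a\in\RR^{d_L}$, and $\|u^L\|_{L^2(\TT^3)}\leq Cd_L^{-1/2}|a|$. For two such vectors $a$ and $\tilde a$, the Cauchy--Schwarz inequality and the disjointness of the balls give
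\[
|F(a)-F(\tilde a)|\leq\frac{L^{3/4}}{\eta_0N^{1/2}}\,\|u^L-\tilde u^L\|_{L^2(\TT^3)}\leq Cd_L^{-1/2}\,|a-\tilde a|\,.
\]
A $\Lambda$-Lipschitz function of a standard Gaussian vector deviates from its mean by more than $t$ with probability at most $2e^{-t^2/(2\Lambda^2)}$~\cite{Ledoux}. So, for large $d_L$ and outside an event of probability $e^{-c\,d_L}$, we have both $F\geq\nu_*$ and $|a|\leq2d_L^{1/2}$.

In that case, at least $\nu_*N$ of the balls contain a $\theta$-chaotic tube. Undoing the rescaling, the sea and the tori in each tube have volume at least $c_0L^{-3/2}$, and the Lyapunov exponent on the sea is at least $c_0L^{1/2}$. This proves (i) and, by Pesin's formula, the lower bound in (ii). Finally, the argument leading to~\eqref{ruelle} gives
\begin{equation}\label{upper}
h(u^L)\leq C\|\nabla u^L\|_{L^2(\TT^3)}\leq CL^{1/2}d_L^{-1/2}|a|\,,
\end{equation}
which is the upper bound in (ii).
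\end{proof}

\begin{remark}\label{R.sharp}
For any $c'>0$, the event $|a|\leq c'd_L^{1/2}$ has probability at least $e^{-C'd_L}$, with $C'$ depending on $c'$. By~\eqref{upper}, the lower bound in Theorem~\ref{T.torus}(ii) fails on this event if $c'$ is small. So the exponent $d_L$ in the theorem cannot be improved.
\end{remark}

\end{document}
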